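\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,bbm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hn}{\mathcal{H}^{n-1}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\one}{\mathbbm{1}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
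\allowdisplaybreaks

\title{The strongly nonlocal Allen--Cahn problem beyond fattening}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Phase transitions, fractional mean curvature flow, BV solutions, Brakke inequality, multiplicity one.}
\subjclass[2020]{35R11, 53E10, 49Q20, 35B25.}

\begin{document}

\begin{abstract}
We consider the limit $\ep\to0$ in the fractional Allen--Cahn equation
\[
\ep\partial_tu^\ep=\I^s_n[u^\ep]-\ep^{-2s}W'(u^\ep)\quad\text{in }(0,\infty)\times\R^n,\ n\ge2 .
\]
Let $\frac{n}{2n+2}<s<\frac12$. For arbitrary initial data with bounded energy and bounded support, we prove that a subsequence converges for all times to a family of sets which moves by fractional mean curvature in the distributional (BV) sense and satisfies a Brakke inequality. The sets have finite classical perimeter at almost every time, no energy is lost at positive times, and the interface has multiplicity one. Nothing is assumed about singularities, fattening or convergence of energies. Just below the exponent $\frac n{2n+2}$, the perimeter bound fails even for smooth flows.
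\end{abstract}

\maketitle

\section{Introduction}

We consider the fractional Allen--Cahn equation
\begin{equation}\label{eq:pde}
\ep\partial_tu^\ep=\I^s_n[u^\ep]-\frac1{\ep^{2s}}W'(u^\ep)\quad\text{in }(0,\infty)\times\R^n,\ n\ge2,
\end{equation}
in the strongly nonlocal range $s<\frac12$. Up to the time scale, it is the gradient flow of
\[
E_\ep(u)=\frac14[u]^2+\frac1{\ep^{2s}}\int_{\R^n}W(u)\,dx,\qquad [u]^2=\iint\frac{|u(x)-u(y)|^2}{|x-y|^{n+2s}}\,dx\,dy .
\]

Hasani and Patrizi \cite{HP1}, completing work of Imbert and Souganidis \cite{IS}, proved that a well-prepared transition layer converges to the level set solution of the fractional mean curvature flow. Their theorem identifies the limit wherever the level set function is not zero. The zero set can fatten \cite{CDNV}, and, as they point out, the jump of the limit is then not located. Their barriers do not show that the interface inside the fat region is a hypersurface, or that it obeys any equation.

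For the local equation this question is answered by Ilmanen's theorem \cite{Il}. The limit is a Brakke flow, which may carry hidden layers of higher multiplicity \cite{BS}. Motion of the phases themselves by mean curvature, in the BV sense of \cite{LSt}, is obtained in \cite{LSi} under the assumption that no energy is lost.

We prove a nonlocal counterpart of these results for $s>\frac n{2n+2}$. The conclusion is stronger than in the local case, since hidden layers and loss of energy are excluded without any assumption.

\subsection{Setting of the problem and main results}
We write $\alpha=2s$ and
\[
\I u(x)=\I^s_n[u](x)=\int_{\R^n}\frac{u(x+h)-u(x)}{|h|^{n+\alpha}}\,dh .
\]
As in \cite{HP1}, the potential $W\in C^{3,\beta}([0,1])$ is positive in $(0,1)$, vanishes together with $W'$ at $0$ and $1$, and satisfies $W''(0)=W''(1)>0$. Let $\phi:\R\to(0,1)$ be the layer solution. It increases from $0$ to $1$, $\phi(0)=\frac12$, and $v(x)=\phi(e\cdot x)$ solves $\I v=W'(v)$ for every unit vector $e$. It satisfies $\dot\phi>0$ and $\phi(-\xi)+1-\phi(\xi)\le C\xi^{-\alpha}$ for $\xi>0$; see \cite{CSi} and \cite[Lemma 5.1]{HP1}. We set $c_0^{-1}=\int_\R\dot\phi^2$.

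Our only assumption on the initial data is that, for some $R_0$ and $E_0$,
\begin{equation}\label{eq:data}
0\le u_0^\ep\le1,\qquad u^\ep_0=0\ \text{ outside }B_{R_0},\qquad E_\ep(u_0^\ep)\le E_0 .
\end{equation}
Let $P_\alpha$ be the fractional perimeter and $\Per$ the classical one. BV solutions, their area measure $\mu$ and their velocity $V$ are defined in Section \ref{sec:flow}.

\begin{thm}\label{thm:main}
Let $\frac n{2n+2}<s<\frac12$, and let $u^\ep$ solve \eqref{eq:pde} with initial data satisfying \eqref{eq:data}. Every sequence $\ep\to0$ has a subsequence for which there are sets $(\Omega_t)_{t\ge0}$ with the following properties for all $T>0$.
\begin{enumerate}[(i)]
\item \emph{No loss of energy.} $u^\ep\to\one_{\Omega_t}$ in $C([0,T];L^2(\R^n))$ and in $L^2(0,T;H^s(\R^n))$, and $E_\ep(u^\ep(t))\to\frac12P_\alpha(\Omega_t)$ in $L^1(0,T)$.
\item \emph{Finite perimeter and multiplicity one.} With $C=C(n,s,W,E_0)$,
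\begin{equation}\label{eq:per}
\int_0^T\Per(\Omega_t)\,dt\le C(1+T),
\end{equation}
and $\ep|\nabla u^\ep|^2\,dx\,dt\rightharpoonup c_0^{-1}\mu$ as Radon measures on $(0,\infty)\times\R^n$.
\item \emph{Motion law.} $(\Omega_t)$ is a BV solution of the fractional mean curvature flow. It satisfies the Brakke inequality \eqref{eq:brakke}, and
\begin{equation}\label{eq:energy}
\frac12P_\alpha(\Omega_T)+\frac1{c_0}\int_{(0,T)\times\R^n}V^2\,d\mu\le\liminf_{\ep\to0}E_\ep(u_0^\ep).
\end{equation}
\end{enumerate}
\end{thm}

The choice $u_0^\ep=\one_{\Omega_0}$ is allowed. Hence every bounded set of finite fractional perimeter is the initial datum of a global BV solution. We are not aware of an earlier existence theorem for such solutions.

The lower bound on $s$ comes from the flow and not from our method.

\begin{thm}\label{thm:sharp}
Let $\frac n{2n+4}<s<\frac n{2n+2}$. There are solutions $\Omega^N_t\subset B_1$ of the fractional mean curvature flow, smooth until they vanish at a time $T_N<1$, such that
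\[
P_\alpha(\Omega_0^N)=1,\qquad\int_0^{T_N}\Per(\Omega^N_t)\,dt\to\infty\quad\text{as }N\to\infty .
\]
\end{thm}

\subsection{Strategies and prior work}
The level set theory of the flow is due to Imbert \cite{Im}, and several interacting layers are treated in \cite{HP2}. For stationary solutions, Millot, Sire and Wang \cite{MSW} proved strong convergence to stationary nonlocal minimal surfaces. Perimeter bounds for such surfaces were obtained in \cite{CSV} under stability and in \cite{WWW} in general. For recent progress on local systems, see \cite{LT}.

The evolution has a difficulty with no local analogue. The energy converges to a fractional perimeter, while the friction is proportional to the classical area of the interface, which the energy does not control. At a fixed time, $u^\ep$ is a critical point up to the force $F=\ep\,\partial_tu^\ep\nabla u^\ep$. The mass of $F$ is bounded by the geometric mean of the dissipation and of the diffuse area $\int\ep|\nabla u^\ep|^2$. So we need a bound on the area which is less than quadratic in the mass of $F$. We must also show that no area hides at small scales, since it would change the mobility.

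Both facts follow from an almost monotonicity formula for area, Proposition \ref{prop:area}. In the Caffarelli--Silvestre extension $U(x,z)$, we follow the hypersurface $\{U_z=0\}$ as $z$ decreases. We weight its area by a local maximum of the energy density, so that the drop of the density pays for the gain of area. The principle that density drops control flatness is that of Naber and Valtorta \cite{NV}, used in \cite{WWW}. Our weighted formula takes the place of their Reifenberg theorems and has asymptotic constant one.

The formula applies near flat points. We count the remaining points by the quantitative stratification of Cheeger and Naber \cite{ChN} when the density is bounded. When it is large, the stress tensor is positive definite because $2s<1$, and we use Serre's compensated integrability \cite{Se}. The profile at scale $\ep$ is identified by the Liouville theorem of Dipierro, Serra and Valdinoci \cite{DSV}. Once the area is known to converge, we pass to the limit along the lines of \cite{LSi}.

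The flows in Theorem \ref{thm:sharp} are self-shrinkers made of concentric spheres. Such shrinkers were found by Cesaroni and Novaga \cite{CN}; we construct ours variationally in order to estimate their size. A related static obstruction is the failure of the fractional Michael--Simon inequality for small orders, due to Julin and Palatucci \cite{JP}.

\subsection{Future directions}
We do not obtain an unconditional result for $s\le\frac n{2n+2}$; see Remark \ref{rem:alls} for a conditional one. Theorem \ref{thm:sharp} leaves open the endpoint, and also whether a fixed smooth initial set can violate the finiteness of the integral in \eqref{eq:per}. We need finite energy, so the profiles of \cite{HP1} must be cut off far from the interface. For systems, an analogue of the Liouville theorem would be required.

\subsection{Organization of the paper}
Section \ref{sec:flow} defines weak solutions and Section \ref{sec:heur} gives heuristics. Section \ref{sec:prel} collects preliminary results. Section \ref{sec:reg} states three lemmas on regular points, and Section \ref{sec:area} derives the area estimates from them. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. The three lemmas are proved in Sections \ref{sec:rigid} and \ref{sec:count}, and Theorem \ref{thm:sharp} in Section \ref{sec:sharp}.

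\subsection{Notations}
The constants $C,c>0$ depend only on $n,s,W,E_0$. Other dependences are shown by subscripts. We set $\HH=\R^n\times[0,\infty)$, with points $Y=(y,z)$, and identify $\R^n$ with $\{z=0\}$. Balls in $\R^n$ are denoted by $B_r(x)$, and $B_r^+(x)=\{Y\in\HH:|Y-x|<r\}$. The total mass of a measure $F$ is $\|F\|$.

\section{Motion by fractional mean curvature}\label{sec:flow}

The fractional perimeter and its first variation along $X\in C^1_c(\R^n;\R^n)$ are
\[
P_\alpha(\Omega)=\int_\Omega\int_{\Omega^c}\frac{dx\,dy}{|x-y|^{n+\alpha}},\qquad
\delta P_\alpha(\Omega)[X]=\int_\Omega\int_{\Omega^c}\frac{k_X(x,y)}{|x-y|^{n+\alpha}}\,dx\,dy,
\]
where $k_X$ is the bounded function
\[
k_X(x,y)=\dv X(x)+\dv X(y)-(n+\alpha)\frac{(x-y)\cdot(X(x)-X(y))}{|x-y|^2}.
\]
If $\Omega$ is smooth and bounded, with outer normal $\nu$, then by \cite[Section 6]{F5}
\[
\delta P_\alpha(\Omega)[X]=\int_{\partial\Omega}H_\alpha\,X\cdot\nu\,d\Hn,\qquad H_\alpha(x)=\mathrm{P.V.}\int\frac{\one_{\Omega^c}(y)-\one_\Omega(y)}{|x-y|^{n+\alpha}}\,dy .
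\]
The fractional mean curvature flow prescribes the outer normal velocity $V=-\frac{c_0}2H_\alpha$. This is the law found in \cite{HP1}, where the curvature has the opposite sign.

\begin{defn}
Let $t\mapsto\one_{\Omega_t}$ be continuous from $[0,\infty)$ to $L^1(\R^n)$, with $\int_0^T\Per(\Omega_t)\,dt<\infty$ for all $T$. Let $\mu=\Hn\llcorner\partial^*\Omega_t\,dt$, and let $\nu$ be the outer normal to the reduced boundary $\partial^*\Omega_t$. We call $(\Omega_t)$ a \emph{BV solution} if there is $V\in L^2(\mu)$ such that $\partial_t\one_{\Omega_t}=V\mu$ in distributions and
\begin{equation}\label{eq:law}
\int V\,X\cdot\nu\,d\mu=-\frac{c_0}2\int_0^\infty\delta P_\alpha(\Omega_t)[X(t,\cdot)]\,dt
\end{equation}
for all $X\in C_c^\infty((0,\infty)\times\R^n;\R^n)$.
\end{defn}

The \emph{Brakke inequality} localizes the dissipation of energy. It states that, for all nonnegative $\varphi\in C_c^\infty((0,\infty)\times\R^n)$,
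\begin{equation}\label{eq:brakke}
\frac1{c_0}\int\varphi V^2\,d\mu\le\frac14\iiint\partial_t\varphi(t,x)\,\frac{|\one_{\Omega_t}(x)-\one_{\Omega_t}(y)|}{|x-y|^{n+\alpha}}\,dy\,dx\,dt+\frac14\int V\,\mathcal R\varphi\,d\mu,
\end{equation}
where
\[
\mathcal R\varphi(t,x)=\int\frac{(\varphi(t,y)-\varphi(t,x))(1-2\one_{\Omega_t}(y))}{|x-y|^{n+\alpha}}\,dy .
\]
Smooth flows satisfy \eqref{eq:brakke} with equality.

\section{Heuristics}\label{sec:heur}

This section is not used in the proofs.

\subsection{The critical exponent}
Consider a set bounded by $N$ roughly equally spaced concentric spheres in $B_L$. Its energy is of order $L^{n-\alpha}N^\alpha$ and its area is of order $NL^{n-1}$. The attractions between neighboring spheres can almost cancel, so the set can be long lived. Along the flow, the radii satisfy $\frac d{dt}\sum r_i^{n+1}=-cP_\alpha$. At unit energy, that is for $L=N^{-\alpha/(n-\alpha)}$, the lifetime is therefore of order $NL^{n+1}$. The time integral of the area is then of order $N^2L^{2n}$, which stays bounded exactly when $\alpha\ge\frac n{n+1}$.

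\subsection{Area across scales}
Where the interface is almost flat at scale $z$, the set $\Gamma_z=\{U_z(\cdot,z)=0\}$ is a smoothing of it at that scale. As $z$ varies, $\Gamma_z$ moves with some normal velocity $v$, and its area changes at the rate $\int vh$, where $h$ is its classical mean curvature. Both $v$ and $h$ vanish for a half-space. So $z|vh|$ is quadratic in the deviation from flatness, as is the derivative $z\partial_z\theta$ of the energy density $\theta$. If $\theta_*$ is the density of a half-space, then $\int_{\Gamma_z}(1+K(\theta-\theta_*))$ should be increasing in $z$ for large $K$.

\section{Preliminary results}\label{sec:prel}

\subsection{Properties of solutions to \eqref{eq:pde}}
Write $u=u^\ep$ and
\[
t_\ep=\ep^{1+\alpha},\qquad\Lambda(t)=\int\ep u_t^2\,dx,\qquad\Sigma_\delta(t)=\{\delta\le u(t,\cdot)\le1-\delta\}.
\]
The solution takes values in $[0,1]$ and satisfies
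\begin{equation}\label{eq:diss}
E_\ep(u(T))+\int_0^T\Lambda\,dt=E_\ep(u^\ep_0).
\end{equation}
Fix $\delta_0\in(0,\frac12)$ such that $W''\ge c$ within distance $\delta_0$ of the wells.

\begin{lem}\label{lem:par}
For small $\ep$ the following hold.
\begin{enumerate}[(a)]
\item For $t\ge t_\ep$, $\ep^2|D^2u|\le C$ and $\ep|\nabla u|\le C\sqrt{\min(u,1-u)}$.
\item $u\le C\ep^\alpha$ for $|x|\ge R_0+2+Ct$.
\item For $w=|\nabla u|$ and for $w=\ep^\alpha|u_t|$,
\[
\int_{t_\ep}^T\!\!\int_{\R^n}w\le C\int_{t_\ep}^T\!\!\int_{\Sigma_{\delta_0}}w+C\ep^\alpha|B_{R_0}|<\infty .
\]
\end{enumerate}
\end{lem}

\begin{proof}
The function $v(\tau,\xi)=u(t_\ep\tau,\ep\xi)$ solves $v_\tau=\I v-W'(v)$. Each application of Duhamel's formula gains $\alpha/2$ derivatives, both in H\"older spaces and in $L^1$-based Besov spaces. Finitely many applications give, for $\tau\ge1$,
\[
\|v(\tau)\|_{C^2}\le C,\qquad\|v(\tau)\|_{W^{1,1}}+\|v_\tau(\tau)\|_{L^1}\le C\|v(\tau-1)\|_{L^1}.
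\]
Since $0\le v\le1$, the first bound gives (a).

The second bound gives $\int w(t_\ep)\le C\ep^{-1}|B_{R_0}|$. Differentiating \eqref{eq:pde} and using Kato's inequality, we find
\[
t_\ep\frac d{dt}\int w\le-\int W''(u)\,w\le-c\int w+C\int_{\Sigma_{\delta_0}}w .
\]
Integration in time proves (c).

For (b), extend $W$ to $\R$ as a $C^3$ function. For a unit vector $e$, let $\bar u=\phi((R_0+1+Bt-x\cdot e)/\ep)+A\ep^\alpha$. If $A$ is large, then $\bar u\ge u$ at $t=0$. Moreover,
\[
\ep\bar u_t-\I\bar u+\ep^{-\alpha}W'(\bar u)=B\dot\phi+A\int_0^1W''(\phi+\lambda A\ep^\alpha)\,d\lambda\ge0
\]
if $B$ is large, because $W''>0$ near the wells and $\dot\phi\ge c$ elsewhere. Hence $u\le\bar u$.
\end{proof}

\subsection{The extension and the monotonicity formula}
For $u:\R^n\to[0,1]$, let $U$ be its extension \cite{CS}. It is the convolution of $u$ with the probability density $cz^\alpha(|y|^2+z^2)^{-(n+\alpha)/2}$. For $z>0$ it is real analytic, solves $\dv(z^{1-\alpha}\nabla U)=0$, and satisfies $|D^kU|\le C_kz^{-k}$. If $u\in H^s$, then $U$ minimizes $\frac\kappa2\int z^{1-\alpha}|\nabla U|^2$ among functions with trace $u$. We fix $\kappa>0$ so that the minimum equals $\frac14[u]^2$.

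\begin{defn}
A \emph{state} in a relatively open set $O\subset\HH$ consists of a function $u:\R^n\to[0,1]$ and three Radon measures on $O$:
\begin{itemize}
\item a positive semidefinite matrix measure $\M$, equal to $\kappa z^{1-\alpha}\nabla U\otimes\nabla U\,dY$ on $\{z>0\}$;
\item a measure $\pp\ge0$ and an $\R^n$-valued measure $F$, both carried by $\{z=0\}$.
\end{itemize}
We require that
\begin{equation}\label{eq:stress}
\frac12\int\Big(\dv\mathbf X+(1-\alpha)\frac{X_z}z\Big)d\tr\M-\int D\mathbf X:d\M+\int\dv_yX\,d\pp=\int X\cdot dF
\end{equation}
for all $\mathbf X=(X,X_z)\in C_c^1(O;\R^{n+1})$ with $X_z=0$ on $\{z=0\}$. The energy measure is $\ee=\frac12\tr\M+\pp$.

An \emph{$\ep$-state} is a state in $\HH$ with $\M(\{z=0\})=0$ and $\pp=\ep^{-\alpha}W(u)\,dy$. A \emph{limit state} is a state with $F=0$ and $u\in\{0,1\}$ a.e.\ in $O\cap\R^n$.
\end{defn}

For $t\ge t_\ep$, the solution $u(t,\cdot)$ is an $\ep$-state with
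\[
F=\ep u_t\nabla u\,dy,\qquad\ee(\HH)\le E_0 .
\]
Indeed, deform $U$ by the flow of $\mathbf X$. The energy of the deformed extension is at least $E_\ep$ of the deformed trace, with equality at time zero. So the two first variations agree. The first is the left side of \eqref{eq:stress}. The second is
\begin{equation}\label{eq:first}
\frac14\iint\frac{|u(x)-u(y)|^2k_X(x,y)}{|x-y|^{n+\alpha}}+\int\frac{W(u)}{\ep^\alpha}\dv X=\int\ep u_t\nabla u\cdot X .
\end{equation}

Passing from $u$ to $u(x+r\,\cdot)$ turns an $\ep$-state into an $\ep/r$-state. The measures $\M,\pp$ acquire the factor $r^{\alpha-n}$, and $F$ the factor $r^{1+\alpha-n}$.

Let $\chi=(1-|Y-x|^2/r^2)_+$ and define
\begin{align*}
\theta(x,r)&=r^{\alpha-n}\int\chi^3\,d\ee,\\
\D(x,r)&=r^{\alpha-n}\Big(\alpha\int\chi^3\,d\pp+\frac6{r^2}\int\chi^2\,(Y-x)\cdot d\M\,(Y-x)\Big)\ge0 .
\end{align*}
The choice $\mathbf X=\chi^3(Y-x)$ in \eqref{eq:stress} gives the monotonicity formula of \cite{CRS,MSW}, with a force term:
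\begin{equation}\label{eq:mono}
|r\partial_r\theta(x,r)-\D(x,r)|\le r^{1+\alpha-n}|F|(B_r(x)).
\end{equation}
Since $n-1-\alpha>0$, it follows that
\begin{equation}\label{eq:mono2}
\theta(x,\rho)\le\theta(x,r)+C\rho^{1+\alpha-n}|F|(B_r(x))\qquad\text{for }\rho\le r .
\end{equation}
Note that $\D(x,r)=0$ means $\pp=0$ and $\M(Y-x)=0$ in $B_r^+(x)$.

\begin{lem}\label{lem:cpt}
Consider states in $O$ with $\ee_j$ locally bounded, $|F_j|\to0$ locally, and $W(u_j)\to0$ in $L^1_{loc}(O\cap\R^n)$. A subsequence converges to a limit state, in the following sense: $U_j\to U$ smoothly in $\{z>0\}$, $u_j\to u$ in $L^2_{loc}(O\cap\R^n)$, the measures converge weakly, and $\theta_j\to\theta$ locally uniformly in $\{(x,r):\overline{B^+_r(x)}\subset O\}$.
\end{lem}

\begin{proof}
Take weak-$*$ limits of $u_j,\M_j,\pp_j$. The extensions converge smoothly, and \eqref{eq:stress} passes to the limit. The bound
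\[
|u_j(y)-U_j(y,h)|^2\le Ch^\alpha\int_0^hz^{1-\alpha}|\partial_zU_j|^2\,dz
\]
gives strong convergence of $u_j$, so $W(u)=0$ a.e.\ in $O\cap\R^n$. The functions $\theta_j$ converge pointwise and are locally equi-Lipschitz.
\end{proof}

A limit state is \emph{flat} if $u=\one_{\{y\cdot e>b\}}$ for some unit vector $e$ and $b\in\R$, $\pp=0$, and $\M(\{z=0\})=0$. Then
\[
U=\Phi(\tau),\qquad\tau=\frac{y\cdot e-b}z,\qquad\Phi'(\tau)=c(1+\tau^2)^{-\frac{1+\alpha}2}.
\]
Thus $z^{1-\alpha}|\nabla U|^2=cz^{-1-\alpha}(1+\tau^2)^{-\alpha}$. It follows that $\theta(x,r)$ is a decreasing function of $|x\cdot e-b|/r$ which vanishes at infinity. We denote its maximum by $\theta_*$.

\section{Regular points and the exceptional set}\label{sec:reg}

\begin{defn}
Let $0<\eta<1$. A point $(x,z)$ with $z>0$ is \emph{$\eta$-regular} for an $\ep$-state if
\[
\sup_{y\in B_{z/\eta}(x)}\theta(y,z/\eta)\le\theta_*+\eta\qquad\text{and}\qquad|F|(B_{2z/\eta}(x))\le\eta z^{n-1-\alpha}.
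\]
The set of all other points is denoted by $\B_\eta$.
\end{defn}

Let $d_\HH$ be the hyperbolic distance, given by the metric $|dY|/z$. By \eqref{eq:mono2}, for each $d>0$ there is $c_d>0$ such that
\begin{equation}\label{eq:nbhd}
\{Y:d_\HH(Y,\B_\eta)\le d\}\subset\B_{c_d\eta}.
\end{equation}

The first two lemmas describe regular points at scales much larger than $\ep$ and at scale $\ep$. They are proved in Section \ref{sec:rigid}.

\begin{lem}\label{lem:flat}
Given $\sigma>0$ and $R>1$, the following holds for all small $\eta$. Let $(x,z)$ be $\eta$-regular for an $\ep$-state, with $z\ge\ep/\eta$ and $\frac14\le U(x,z)\le\frac34$. Translate and rescale so that $(x,z)=(0,1)$. Then on $B_R\times[R^{-1},R]$ the functions $U$ and $\theta$ are within $\sigma$ of those of a flat state, in $C^4$ and in $C^0$ respectively.
\end{lem}

\begin{lem}\label{lem:layer}
Given $\delta,\sigma>0$ and $R>1$, the following holds for all small $\eta$. Let $t\ge t_\ep$ and $x\in\Sigma_\delta(t)$. Suppose that
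\begin{equation}\label{eq:good}
(x,\ep)\text{ is $\eta$-regular for }u(t,\cdot)\qquad\text{and}\qquad\int_{B_{\ep/\eta}(x)}\ep u_t^2\le\eta\,\ep^{n-1-2\alpha}.
\end{equation}
Then $\xi\mapsto u(t,x+\ep\xi)$ is within $\sigma$ in $C^1(B_R)$ of $\phi(e\cdot\xi+b)$, for some unit vector $e$ and some $b$ with $\delta\le\phi(b)\le1-\delta$.
\end{lem}

The third lemma says that the exceptional set has codimension larger than one. It is proved in Section \ref{sec:count}, and it is the only place where the lower bound on $s$ is used.

\begin{lem}\label{lem:count}
Let $\alpha>\frac n{n+1}$. There is $\gamma=\gamma(n,\alpha)\in(0,\alpha)$ such that, for every $\eta$ and every $\ep$-state with $\ee(\HH)\le E_0$,
\[
|\{x:(x,z)\in\B_\eta\}|\le C_\eta\,z^{1+\gamma}(1+\|F\|)\qquad\text{for }\ep\le z\le1 .
\]
\end{lem}

\section{Almost monotonicity of the area}\label{sec:area}

From here through Section \ref{sec:proof} we assume $\alpha>\frac n{n+1}$. For an $\ep$-state with $\ee(\HH)\le E_0$, define
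\[
\Gamma=\{U_z=0,\ \tfrac14<U<\tfrac34\},\qquad\Gamma_z=\{x:(x,z)\in\Gamma\},
\]
\[
\zeta=\min\{1,d_\HH(\cdot,\B_\eta)\},\qquad\A(z)=\int_{\Gamma_z}\zeta(x,z)\,d\Hn(x).
\]
For a flat state with interface $P$, the function $U_z$ vanishes exactly on $P\times(0,\infty)$, and its normal derivative there is not zero. So Lemma \ref{lem:flat} has the following consequence for any fixed $R$ and small $\eta$. Around each point to which that lemma applies, and after rescaling, $\Gamma\cap(B_R\times[R^{-1},R])$ is a single graph over part of $P\times(0,\infty)$. The $C^3$ norm of this graph tends to zero with $\eta$.

\begin{prop}\label{prop:area}
Let $0<\sigma<\frac12$. There is $R_\sigma$ such that, for all sufficiently small $\eta$ and all $\ep/\eta\le z\le\ell\le1$,
\begin{gather}
\A(z)\le(1+\sigma)\A(\ell)+C_\eta\,\ell^\gamma(1+\|F\|),\label{eq:Amono}\\
\A(\ell)\le C\ell^{\alpha-1},\qquad\A(\ell)\le(1+\sigma)\int_{\{\dist(\cdot,\Gamma_\ell)\le R_\sigma\ell\}}|\nabla_yU(y,\ell)|\,dy .\label{eq:Atop}
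\end{gather}
\end{prop}

\begin{proof}
\emph{Step 1: proof of \eqref{eq:Atop}.} Let $x\in\Gamma_\ell$ with $\zeta(x,\ell)>0$. Then $\theta(x,\ell)\ge\theta_*/2$ and $\Hn(\Gamma_\ell\cap B_{30\ell}(x))\le C\ell^{n-1}$. Vitali's covering lemma gives the first bound. It also shows that $\Gamma\cap\{\zeta>0\}$ is bounded in each strip $\{z_1\le z\le z_2\}$ with $z_1\ge\ep/\eta$.

Choose $R_\sigma$ with $\Phi(R_\sigma)-\Phi(-R_\sigma)>1-\sigma/8$. For small $\eta$, the normal segments to $\Gamma_\ell$ of length $2R_\sigma\ell$ centered at such points $x$ are disjoint. The Jacobian of the normal map is at least $1-\sigma/8$, and $U(\cdot,\ell)$ changes by at least $1-\sigma/4$ along each segment. The area formula gives the second bound.

\smallskip
\emph{Step 2: the density drop controls the change of area.} On $\Gamma\cap\{\zeta>0\}$, let $v$ be the normal velocity of $\Gamma_z$ with respect to $z$, and let $h$ be its classical mean curvature. Both $|v|$ and $z|h|$ are small with $\eta$. Put $a=1/(100n)$ and
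\[
m(x,z)=\max_{|y-x|\le az}\theta(y,10z),\qquad\mathfrak d(x,z)=\min_{|y-x|\le az}\D(y,10z).
\]
We claim that
\begin{equation}\label{eq:key}
z|vh|(x,z)\le Cz^{1-n}\int_{\Gamma_z\cap B_{2z}(x)}\mathfrak d(\cdot,z)\,d\Hn .
\end{equation}

Normalize so that $(x,z)=(0,1)$ and the approximating plane is parallel to $\{y_n=0\}$. Call the integral $\beta^2$. Let $p_0=0$ and $p_i=e_i$ for $1\le i<n$. Each set $\Gamma_1\cap B_a(p_i)$ has area at least $c$. Hence there are points $y^i\in B_{2a}(p_i)$ with $\D(y^i,10)\le C\beta^2$.

The functions $w_i=(Y-y^i)\cdot\nabla U$ solve the same equation as $U$. Their $L^2$ norms on $B_3\times(\frac14,3)$ are at most $C\beta$. By interior estimates, their $C^3$ norms near $(0,1)$ are at most $C\beta$.

After a small rotation, all the points $y^i$ lie in a plane $\{y_n=b\}$, and the vectors $y^i-y^0$ form a uniformly nondegenerate basis of $\{y_n=0\}$. Taking differences of the $w_i$, we obtain in $C^3$ near $(0,1)$
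\[
\partial_jU=O(\beta)\quad(j<n),\qquad(y_n-b)\partial_nU+zU_z=O(\beta).
\]
At $(0,1)$ we have $U_z=0$, $|\partial_nU|\ge c$ and $|\partial_nU_z|\ge c$. The second relation therefore gives $b=O(\beta)$, and its $z$-derivative gives $U_{zz}=O(\beta)$. Hence $|v|=|U_{zz}|/|\nabla_yU_z|\le C\beta$.

Write $\Gamma_1$ as a graph $y_n=f(y_1,\dots,y_{n-1})$ and differentiate $U_z=0$ twice along it. The first relation gives $|\nabla f|+|D^2f|\le C\beta$ at the origin. So $|h|\le C\beta$, and \eqref{eq:key} follows.

\smallskip
\emph{Step 3: the weighted area.} Let $\partial^\circ$ denote the $z$-derivative along the normal trajectories $x(z)$ of $\Gamma_z$. Since $|v|\le a$, the balls $\overline B_{az}(x(z))$ increase with $z$. A point which attains the maximum in $m$ thus remains admissible at larger heights. The function $m$ is locally Lipschitz, and \eqref{eq:mono} gives
\begin{equation}\label{eq:m}
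z\,\partial^\circ m\ge\mathfrak d-Cz^{1+\alpha-n}|F|(B_{11z}(x))\quad\text{a.e.\ on }\Gamma\cap\{\zeta>0\}.
\end{equation}

Let $N_z=\{x\in\Gamma_z:0<d_\HH((x,z),\B_\eta)<4\}$. If $x\in N_z$, then $B_z(x)\times\{z\}\subset\B_{c_5\eta}$ by \eqref{eq:nbhd}. A covering argument and Lemma \ref{lem:count} give
\[
\Hn(N_z)\le C_\eta z^\gamma(1+\|F\|).
\]
If $x\in\Gamma_z\setminus N_z$ and $\zeta(x,z)>0$, then $\zeta(\cdot,z)=1$ on $B_{2z}(x)$. By \eqref{eq:key} and Fubini's theorem, there is $K=K(n,\alpha)$ such that
\begin{equation}\label{eq:K}
2\int_{\Gamma_z}\zeta\,z|vh|\le K\int_{\Gamma_z}\zeta\,\mathfrak d+C\,\Hn(N_z).
\end{equation}

Take $\eta$ so small that $K|m-\theta_*|\le\sigma/4$ on $\Gamma\cap\{\zeta>0\}$. This is possible by Lemma \ref{lem:flat}. Define
\[
\A^*(z)=\int_{\Gamma_z}\psi\,d\Hn,\qquad\psi=\zeta\,(1+K(m-\theta_*)).
\]
The function $\psi$ is Lipschitz, and in each strip it is compactly supported in the smooth part of $\Gamma$. So $(\A^*)'=\int_{\Gamma_z}(\partial^\circ\psi+\psi vh)$, with the appropriate orientation of $h$. We have $z|\partial^\circ\zeta|\le2$, and $\partial^\circ\zeta=0$ almost everywhere outside the sets $N_z$. Fubini's theorem also gives
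\[
\int_{\Gamma_z}\zeta\,|F|(B_{11z}(x))\,d\Hn(x)\le Cz^{n-1}\|F\| .
\]
Combining these facts with \eqref{eq:m} and \eqref{eq:K}, we find
\[
z(\A^*)'(z)\ge-Cz^\alpha\|F\|-C\,\Hn(N_z)\ge-C_\eta z^\gamma(1+\|F\|).
\]
Since $|\A^*-\A|\le\frac\sigma4\A$, integration gives \eqref{eq:Amono}.
\end{proof}

We now transfer this estimate to the solution. Set
\[
g=\dot\phi\circ\phi^{-1},\qquad\Xi(t)=1+\|F(t)\|+\Lambda(t).
\]

\begin{prop}\label{prop:time}
Let $0<\delta,\sigma<\frac12$, and let $\eta=\eta(\sigma)$ be small. For $t\ge t_\ep$ and small $\ep$ there is a set $G(t)\subset\R^n$ such that
\begin{gather}
|\R^n\setminus G(t)|\le C_{\delta,\sigma}\,\ep^{1+\gamma}\,\Xi(t),\label{eq:G1}\\
\big|\ep|\nabla u|-g(u)\big|\le\sigma g(u)\quad\text{on }G(t)\cap\Sigma_\delta(t),\label{eq:G2}\\
\int_{\Sigma_\delta(t)}|\nabla u|\le(1+\sigma)^2\A(\ell)+C_{\delta,\sigma}\,\ell^\gamma\,\Xi(t)\quad\text{for }C_{\delta,\sigma}\,\ep\le\ell\le1 .\label{eq:G3}
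\end{gather}
\end{prop}

\begin{proof}
Choose $L\ge1/\eta$ so large that the extension of every layer in Lemma \ref{lem:layer} takes a value in $[\frac25,\frac35]$ at $(0,L)$. Let $z=L\ep$. Let $G(t)$ be the set of points satisfying \eqref{eq:good} with a parameter $\eta'$, which will be small in terms of $\delta,\sigma,\eta,L$. Then \eqref{eq:G1} follows from Lemma \ref{lem:count} and Chebyshev's inequality, and \eqref{eq:G2} follows from Lemma \ref{lem:layer}.

Let $x\in G(t)\cap\Sigma_\delta(t)$, and let $e$ be the direction of the layer given by Lemma \ref{lem:layer}. For small $\eta'$, we have $U(x,z)\in[\frac13,\frac23]$ and the direction of $\nabla_yU(x,z)$ is as close to $e$ as we wish. Moreover, $(x,z)$ is as far from $\B_\eta$ as we wish, by \eqref{eq:nbhd}.

By Lemma \ref{lem:flat}, the point $y\in\Gamma_z$ nearest to $x$ satisfies $|x-y|\le C_1z$ with $C_1=C_1(\alpha)$. Also $\zeta(y,z)=1$, and the normal $\nu$ to $\Gamma_z$ at $y$ is almost parallel to $\nabla_yU(x,z)$, hence to $e$. Since $\int\dot\phi=1$, Lemma \ref{lem:layer} gives
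\[
\int_{-C_1z}^{C_1z}|\nabla u|(y+\tau\nu)\,d\tau\le1+\frac\sigma4
\]
for small $\eta$ and $\eta'$. The Jacobian of the normal map along this segment is at most $1+\sigma/4$. By the area formula,
\[
\int_{G(t)\cap\Sigma_\delta(t)}|\nabla u|\le(1+\sigma)\A(z).
\]
We conclude by \eqref{eq:Amono}, using \eqref{eq:G1} and $|\nabla u|\le C/\ep$ outside $G(t)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix $T>0$; a diagonal argument then covers all $T$. In this section, $\iint$ denotes integration over $(t_\ep,T)\times\R^n$, and $\iint_{\Sigma_\delta}$ denotes integration over its part where $\delta\le u\le1-\delta$.

\smallskip
\emph{Step 1: the a priori bound.} Let $J=\iint|\nabla u|$, which is finite. By \eqref{eq:diss} and Lemma \ref{lem:par}(a),
\[
\int_{t_\ep}^T\|F\|\,dt\le E_0^{1/2}\Big(\iint\ep|\nabla u|^2\Big)^{1/2}\le CJ^{1/2}.
\]
Apply Lemma \ref{lem:par}(c), and then \eqref{eq:G3} and \eqref{eq:Atop} with $\delta=\delta_0$, $\sigma=\frac14$, $\ell=1$. For small $\ep$ we get $J\le C(1+T)+CJ^{1/2}$. Hence
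\begin{equation}\label{eq:J}
\iint|\nabla u|+\int_{t_\ep}^T\Xi\,dt\le C(1+T).
\end{equation}
From now on, constants may depend on $T$ and $R_0$.

On $G(t)\cap\Sigma_\delta(t)$ we have $\ep|\nabla u|\ge c_\delta$. So Proposition \ref{prop:time} and \eqref{eq:Atop} give, for intervals $I\subset[t_\ep,T]$, fixed $\ell\in(0,1]$ and small $\ep$,
\begin{equation}\label{eq:vol}
\frac1\ep\int_I|\Sigma_\delta(t)|\,dt\le C_\delta\big(\ell^{\alpha-1}|I|+\ell^\gamma\big).
\end{equation}
Since $\sigma$ is arbitrary in \eqref{eq:G1}--\eqref{eq:G2}, we deduce
\begin{equation}\label{eq:equi}
\frac1\ep\iint_{\Sigma_\delta}\big(\ep|\nabla u|-g(u)\big)^2\to0 .
\end{equation}
Finally, Lemma \ref{lem:par}(a) and \eqref{eq:J} give
\begin{equation}\label{eq:tail}
\iint_{\Sigma_\delta^c}\ep|\nabla u|^2\le C\sqrt\delta .
\end{equation}

\smallskip
\emph{Step 2: proof of (i) and \eqref{eq:per}.} Let $q_\delta(u)=\min(\max(u,\delta),1-\delta)-\delta$ and $\tilde u=q_{\delta_0}(u)/(1-2\delta_0)$. Then $\|u-\tilde u\|_{L^2}^2\le C\int W(u)\le C\ep^\alpha$. By \eqref{eq:diss} and \eqref{eq:vol},
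\[
\int_I\int|\partial_t\tilde u|\le C\big(\ell^{\alpha-1}|I|+\ell^\gamma\big)^{1/2}.
\]
For $t\le t_\ep$, \eqref{eq:diss} gives $\|u(t)-u_0^\ep\|^2_{L^2}\le E_0\ep^\alpha$. Hence the maps $t\mapsto u(t)\in L^2$ are asymptotically equicontinuous.

They are bounded in $H^s$. By Lemma \ref{lem:par}(b), outside a fixed ball $\int u^2\le C\int W(u)\le C\ep^\alpha$. So a subsequence converges in $C([0,T];L^2)$, and the limit is a characteristic function $\one_{\Omega_t}$. Estimate \eqref{eq:per} follows from \eqref{eq:J} by lower semicontinuity.

For every $\rho>0$ we have the elementary inequality
\[
[w]^2\le C\rho^{1-\alpha}\|w\|_{L^\infty}\|Dw\|+C\rho^{-\alpha}\|w\|_{L^2}^2 .
\]
We apply it to $w=u-\one_{\Omega_t}$ and to $w=W'(u)$. By \eqref{eq:J} and \eqref{eq:per}, both tend to zero in $L^2(0,T;H^s)$. Multiplying \eqref{eq:pde} by $W'(u)$, we obtain
\[
\ep^{-\alpha}\iint W'(u)^2\le\int_{t_\ep}^T[u]\,[W'(u)]\,dt+\iint\ep|u_t|\,|W'(u)|\to0 .
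\]
Since $W(u)\le CW'(u)^2+C\one_{\Sigma_{\delta_0}}$, it follows from \eqref{eq:vol} that $\ep^{-\alpha}\iint W(u)\to0$. This proves (i).

\smallskip
\emph{Step 3: there is no hidden area.} Fix $\delta,\sigma,\ell$. By Lemma \ref{lem:par}(b), the sets $\Gamma_\ell$ stay in a fixed ball. Moreover, $\nabla_yU(\cdot,\ell)$ converges uniformly to the convolution of $D\one_{\Omega_t}$ with a probability density. So \eqref{eq:G3} and \eqref{eq:Atop} give
\[
\limsup_{\ep\to0}\iint_{\Sigma_\delta}|\nabla u|\le(1+\sigma)^3\int_0^T\Per(\Omega_t)\,dt+C_{\delta,\sigma}\ell^\gamma .
\]
Letting $\ell\to0$ and then $\sigma\to0$, we obtain
\begin{equation}\label{eq:strict}
\limsup_{\ep\to0}\iint_{\Sigma_\delta}|\nabla u|\le\int_0^T\Per(\Omega_t)\,dt .
\end{equation}

Let $Z\in C_c^1((0,T)\times\R^n;\R^n)$ with $|Z|\le1$, and put $\omega(Z)=\int_{\{t<T\}}(1-Z\cdot\nu)\,d\mu$. This number can be made arbitrarily small, and $\int_{\{t<T\}}|Z-\nu|^2d\mu\le2\omega(Z)$. For $\delta'<\delta$,
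\[
\iint_{\Sigma_{\delta'}}Z\cdot\nabla u=-\iint q_{\delta'}(u)\dv Z\to-(1-2\delta')\int Z\cdot\nu\,d\mu .
\]
Add this to \eqref{eq:strict} with $\delta'$ in place of $\delta$, and let $\delta'\to0$. The resulting integrand is nonnegative, so
\begin{equation}\label{eq:tilt}
\limsup_{\ep\to0}\iint_{\Sigma_\delta}\big(|\nabla u|+Z\cdot\nabla u\big)\le\omega(Z).
\end{equation}
Now $|\nabla u+|\nabla u|Z|^2\le2|\nabla u|(|\nabla u|+Z\cdot\nabla u)$. Together with \eqref{eq:equi}, this gives
\begin{equation}\label{eq:align}
\limsup_{\ep\to0}\frac1\ep\iint_{\Sigma_\delta}|\ep\nabla u+g(u)Z|^2\le C\omega(Z).
\end{equation}

Let $\Psi_\delta(r)=\int_0^rg\one_{[\delta,1-\delta]}$ and $k_\delta=\Psi_\delta(1)$. Then $k_\delta\to c_0^{-1}$ as $\delta\to0$. We have $-Z\cdot\nabla\Psi_\delta(u)\rightharpoonup k_\delta\,Z\cdot\nu\,\mu$, so \eqref{eq:tilt} implies $|\nabla\Psi_\delta(u)|\rightharpoonup k_\delta\mu$. By \eqref{eq:equi},
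\begin{equation}\label{eq:meas}
\ep|\nabla u|^2\one_{\Sigma_\delta}\rightharpoonup k_\delta\mu,\qquad\ep^{-1}g(u)^2\one_{\Sigma_\delta}\rightharpoonup k_\delta\mu .
\end{equation}
In view of \eqref{eq:tail}, this completes the proof of (ii).

\smallskip
\emph{Step 4: the motion law.} The functions $\partial_t\Psi_\delta(u)=g(u)u_t\one_{\Sigma_\delta}$ are bounded in $L^1$ and converge weakly to $k_\delta\,\partial_t\one_{\Omega_t}$. Let $\varphi\ge0$ be bounded and continuous, and let $\psi\in C_c((0,T)\times\R^n)$. By the Cauchy--Schwarz inequality and \eqref{eq:meas},
\[
k_\delta\,|\langle\partial_t\one_{\Omega_t},\varphi\psi\rangle|\le\liminf_{\ep\to0}\Big(\iint\varphi\,\ep u_t^2\Big)^{1/2}\Big(k_\delta\int\varphi\psi^2\,d\mu\Big)^{1/2}.
\]
Taking $\varphi=1$, we see that $\partial_t\one_{\Omega_t}=V\mu$ with $V\in L^2(\mu)$. Letting $\delta\to0$, we get by duality
\begin{equation}\label{eq:lsc}
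\frac1{c_0}\int_{\{t<T\}}\varphi V^2\,d\mu\le\liminf_{\ep\to0}\iint\varphi\,\ep u_t^2 .
\end{equation}
With $\varphi=1$, \eqref{eq:diss} and Fatou's lemma give \eqref{eq:energy}.

Let $X\in C_c^\infty((0,T)\times\R^n;\R^n)$ and integrate \eqref{eq:first} in time. By (i) and Step 2, the left side converges to $\frac12\int\delta P_\alpha(\Omega_t)[X]\,dt$. The right side equals
\[
-\iint\partial_t\Psi_\delta(u)\,Z\cdot X+\iint_{\Sigma_\delta}u_t\,(\ep\nabla u+g(u)Z)\cdot X+\iint_{\Sigma_\delta^c}\ep u_t\nabla u\cdot X .
\]
The first term converges to $-k_\delta\int V\,Z\cdot X\,d\mu$. By \eqref{eq:align} and \eqref{eq:tail}, the other two are in the limit at most $C_X(\omega(Z)^{1/2}+\delta^{1/4})$ in absolute value. Letting $\omega(Z)\to0$ and $\delta\to0$ proves \eqref{eq:law}.

\smallskip
\emph{Step 5: the Brakke inequality.} Let $\varphi\ge0$ belong to $C_c^\infty((0,T)\times\R^n)$, and set
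\[
e_\ep(x)=\frac14\int\frac{|u(x)-u(y)|^2}{|x-y|^{n+\alpha}}\,dy+\frac{W(u(x))}{\ep^\alpha},\qquad Tu(x)=\int u(y)\,\frac{\varphi(y)-\varphi(x)}{|x-y|^{n+\alpha}}\,dy .
\]
Differentiating $\int\varphi e_\ep\,dx$ in time and using \eqref{eq:pde}, we find
\[
\iint\varphi\,\ep u_t^2=\iint e_\ep\,\partial_t\varphi+\frac12\iint u_t\,(u\,\I\varphi-Tu).
\]
The first term on the right converges by (i). By Lemma \ref{lem:par}(c), \eqref{eq:diss} and \eqref{eq:vol}, $\iint|u_t|$ is bounded. Hence $u_t\rightharpoonup V\mu$ and $uu_t\rightharpoonup\frac12V\mu$ as finite measures. Also $Tu$ converges uniformly to $T\one_{\Omega_t}$. This function and $\I\varphi$ are continuous and vanish at infinity. Since $\I\varphi-2T\one_{\Omega_t}=\mathcal R\varphi$, inequality \eqref{eq:brakke} follows from \eqref{eq:lsc}.\qed

\section{Proof of Lemmas \ref{lem:flat} and \ref{lem:layer}}\label{sec:rigid}

We first prove two rigidity results for limit states. They allow a defect measure on $\{z=0\}$, and the second uses Federer's dimension reduction.

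\begin{lem}\label{lem:split}
Let $y^0,\dots,y^{n-1}\in\R^n$ be affinely independent. Suppose that a limit state in $O=B_r^+(y^0)$ satisfies $\pp=0$ and $\M(Y-y^i)=0$ for all $i$. Then either $\ee=0$ in $O$, or the state is flat and its interface is the plane $P$ through the points $y^i$.
\end{lem}

\begin{proof}
Take $y^0=0$ and $P=\{y_n=0\}$. Then $\M e_j=0$ for $j<n$, and $\M Y=0$. By analyticity, $U$ depends only on $y_n/z$ in all of $\{z>0\}$. The equation for $U$ then gives $U=c_1+c_2\Phi(y_n/z)$. Since $u\in\{0,1\}$ near $0$, $u$ is constant or is the characteristic function of one side of $P$.

Let $\M^0$ be the part of $\M$ on $\{z=0\}$. Use \eqref{eq:stress} with $\mathbf X=\psi(y)\,z\,\xi(z/h)\,e_z$, where $\xi$ is a cutoff equal to $1$ near $0$, and let $h\to0$. This gives
\[
(1-\tfrac\alpha2)\tr\M^0=\M^0_{zz}.
\]
Outside $P$, the measure $\M^0$ annihilates all horizontal vectors. So $\tr\M^0=\M^0_{zz}$ there, and $\M^0=0$ outside $P$.

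By \eqref{eq:mono2}, $\ee(B^+_\rho(y))\le C\rho^{n-\alpha}$ locally uniformly in $y$. A compact subset of $P$ is covered by $C\rho^{1-n}$ such balls. Since $\alpha<1$, we get $\ee(P)=0$.
\end{proof}

\begin{lem}\label{lem:rigid}
A limit state in $\HH$ with $\theta\le\theta_*$ everywhere and $u$ not constant is flat.
\end{lem}

\begin{proof}
Call $y$ a \emph{two-phase point} if the averages of $u$ over $B_{\rho_j}(y)$ stay away from $0$ and $1$ for some sequence $\rho_j\to0$. Every connected open set in which $u$ is not a.e.\ constant contains such a point. Indeed, by continuity of averages it contains an arbitrarily small closed ball on which the average is $\frac12$. Repeat this inside that ball, and take the common point of the nested balls. In particular, the two-phase points are not contained in any affine subspace of dimension $n-2$, since the complement of such a subspace is connected.

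Let $y$ be a two-phase point and $\bar\theta=\theta(y,0^+)$. We claim that $\bar\theta\ge\theta_*$. Blow up at $y$ along $\rho_j$, using Lemma \ref{lem:cpt}. We obtain a limit state with $u$ not constant and $\theta(0,\cdot)\equiv\bar\theta$. So $\pp=0$ and $\M Y=0$. All its densities are at most $\bar\theta$, because $\theta(y',r)$ increases in $r$ and $|\nabla_{y'}\theta(y',r)|\le C/r$.

Suppose that such a state satisfies $\M\tau=0$ for all $\tau$ in a subspace $S\subset\R^n$ of dimension at most $n-2$. Blow it up at a two-phase point $y'\notin S$. The new state again has $u$ not constant, $\pp=0$, $\M Y=0$ and densities at most $\bar\theta$. In addition, the old relation $\M Y=0$ becomes $\M y'=0$. So $S$ is replaced by $S+\R y'$. Starting from $S=\{0\}$, we reach $\dim S=n-1$. That state is flat by Lemma \ref{lem:split}, so $\theta_*\le\bar\theta$.

Returning to the original state, we have $\theta(y,\cdot)\equiv\theta_*$, and hence $\D(y,\cdot)\equiv0$, at every two-phase point. There are $n$ affinely independent such points, and Lemma \ref{lem:split} applies.
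\end{proof}

\subsection{Proof of Lemma \ref{lem:flat}}
Suppose that the lemma fails along a sequence $\eta_j\to0$, and normalize so that $(x,z)=(0,1)$. Then $\ep_j\le\eta_j$ and $|F_j|\to0$ locally. By \eqref{eq:mono2}, $\limsup\theta_j(y,r)\le\theta_*$ for all $y$ and $r$. Lemma \ref{lem:cpt} gives a limit state in $\HH$ with $\theta\le\theta_*$ and $\frac14\le U(0,1)\le\frac34$. It is flat by Lemma \ref{lem:rigid}, which is a contradiction.\qed

\subsection{Proof of Lemma \ref{lem:layer}}
We use two known results, written for wells at $0$ and $1$.
\begin{enumerate}[(A)]
\item \cite[Theorems 1.1 and 4.1]{MSW}. Let $v_j:\R^n\to[0,1]$ solve $\I v_j=\ep_j^{-\alpha}W'(v_j)$, with $\ep_j\to0$ and locally bounded energy. Along a subsequence, the extensions converge strongly in $H^1(z^{1-\alpha}dY)$ on bounded subsets of $\HH$, and $\ep_j^{-\alpha}W(v_j)\to0$ in $L^1_{loc}$.
\item \cite[Theorem 1.2]{DSV}. Let $v:\R^n\to(0,1)$ solve $\I v=W'(v)$. Suppose that there are $a_R\downarrow0$ and unit vectors $e_R$ such that, in $B_R$ for all large $R$, $v\le\delta_0$ where $e_R\cdot x\le-a_RR$, and $v>1-\delta_0$ where $e_R\cdot x>a_RR$. Then $v$ depends on one variable only.
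\end{enumerate}

Suppose that the lemma fails along $\eta_j\to0$, and let $v_j(\xi)=u(t_j,x_j+\ep_j\xi)$. By Lemma \ref{lem:par}(a), a subsequence converges in $C^1_{loc}$ to a function $v$ with $\delta\le v(0)\le1-\delta$. The second condition in \eqref{eq:good} gives $\I v_j-W'(v_j)\to0$ in $L^2_{loc}$. So $\I v=W'(v)$, and $0<v<1$ by the strong maximum principle.

The uniform Lipschitz bound gives $z^{1-\alpha}|\nabla U_j|^2\le C(z^{1-\alpha}+z^{\alpha-1})$. By dominated convergence, $v$ is a $1$-state with $F=0$, and $\theta\le\theta_*$ by \eqref{eq:mono2}. It suffices to show that $v$ is a layer.

Let $R_j\to\infty$. A subsequence of $v(R_j\,\cdot)$ converges to a limit state with $\theta\le\theta_*$. By monotonicity, its density at the origin is positive. By (A), it has $\pp=0$ and $\M(\{z=0\})=0$, so its trace is not constant. By Lemma \ref{lem:rigid}, it is flat, with some interface $P$.

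Suppose that $y_j\to y$ and that $v(R_jy_j)$ stays away from $0$ and $1$. The potential energy and the Lipschitz bound give $\theta(R_jy_j,1)\ge c'>0$ for $v$. By monotonicity, the flat limit has $\theta(y,\rho)\ge c'$ for all $\rho>0$. So $y\in P$. Therefore $0\in P$, and $v(R_j\,\cdot)$ converges locally uniformly to $0$ and $1$ on the two sides of $P$.

Since the sequence $R_j$ was arbitrary, (B) applies. Thus $v$ is one-dimensional, with limits $0$ and $1$ at infinity. By the sliding method, such a solution is unique up to translation \cite{CSi}. Hence $v=\phi(e\cdot\xi+b)$.\qed

\section{Proof of Lemma \ref{lem:count}}\label{sec:count}

Since $\alpha>\frac n{n+1}$, we can fix $q$ and $\gamma$ with
\[
\frac1\alpha<q<\frac n{n-\alpha},\qquad0<\gamma<\min\{\alpha q-1,\ \alpha-(n-\alpha)(q-1)\}.
\]
In particular, $q<\frac n{n-1}$ and $\alpha q<2$.

Let $L\ge100$ be an integer to be chosen, and put $r_k=L^{-k}$. Let $\mathcal Q_k$ be nested grids of closed cubes of diameter $r_k/100$. For $Q\in\mathcal Q_k$ with center $x_Q$, set
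\[
\theta_Q=\max_{x\in Q}\theta(x,r_k),\qquad f_Q=r_k^{1+\alpha-n}|F|(B_{2r_k}(x_Q)).
\]
Below, $Q'$ runs over the $L^n$ children of $Q$. By \eqref{eq:mono2} and the definition of $\theta$,
\begin{equation}\label{eq:child}
\theta_{Q'}\le\theta_Q+C_Lf_Q,\qquad\theta_{Q'}\le L^{n-\alpha}\theta_Q .
\end{equation}

\subsection{Large density}
We claim that, with $C$ independent of $L$,
\begin{equation}\label{eq:large}
\sum_{Q'}\theta_{Q'}^q\le CL^{n-\alpha q}\theta_Q^q+C_L(1+f_Q)^q .
\end{equation}
We use Serre's inequality \cite[Theorem 2.3]{Se}: if $A\in C_c^1(\R^n)$ takes values in the positive semidefinite symmetric matrices, then
\[
\int(\det A)^{\frac1{n-1}}\le C\Big(\int|\dv A|\Big)^{\frac n{n-1}} .
\]

Normalize so that $r_k=1$ and $x_Q=0$, and let $\rho=1/L$. Let $\varphi\ge0$ be a smooth function of unit mass, supported in $B_{4\rho}$, with $\varphi\ge c\rho^{-n}$ on $B_{2\rho}$. Let $\xi(z)\in[0,1]$ be a cutoff equal to $1$ for $z\le2\rho$ and to $0$ for $z\ge4\rho$. Denote by $\M'$ the horizontal $n\times n$ block of $\M$, and define for $x\in B_{1/4}$
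\[
e(x)=\int\varphi(x-y)\xi(z)\,d\ee,\qquad S(x)=\int\varphi(x-y)\xi(z)\,d\M' .
\]

First use \eqref{eq:stress} with $\mathbf X=\varphi(x-y)\xi(z)e_j$. The terms containing $\xi'$ are bounded by $C_L$, since $|\nabla U|\le C/z$. Hence
\[
|\dv(eI-S)|\le C_L(1+f_Q).
\]
Next use \eqref{eq:stress} with $\mathbf X=\varphi(x-y)\,z\,\xi(z)e_z$. The terms containing $z\xi'$ or $z\nabla\varphi$ are bounded by $C_L$, since $z^{2-\alpha}|\nabla U|^2\le Cz^{-\alpha}$ is integrable near $z=0$. What remains is
\[
\Big|\int\varphi\,\xi\,d\big((1-\tfrac\alpha2)\tr\M-\M_{zz}\big)\Big|\le C_L .
\]
So $\tr S\le\alpha e+C_L$. As $S\ge0$, the matrix $A=(e+C_L)I-S$ satisfies
\[
A\ge(1-\alpha)\,e\,I,\qquad|A|\le C(e+C_L).
\]

Apply Serre's inequality to $\psi A$, where $\psi$ is a fixed cutoff between $B_{1/8}$ and $B_{1/4}$. Since $\int_{B_{1/4}}e\le\ee(B^+_{1/2})\le C\theta_Q$, we obtain
\[
\|e\|_{L^{n/(n-1)}(B_{1/8})}\le C\theta_Q+C_L(1+f_Q).
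\]
For $x\in Q'$ we have $\theta_{Q'}\le\rho^{\alpha-n}\ee(B^+_{2\rho}(x))\le C\rho^\alpha e(x)$. Therefore $\sum\theta_{Q'}^q\le C\rho^{\alpha q-n}\int_Qe^q$, and \eqref{eq:large} follows from H\"older's inequality.

\subsection{Bounded density}
Let $\theta_1=\theta_*+\eta/2$. We claim that for all $L$ and $\Theta$ there is $\lambda\in(0,1)$ with the following property. If $\theta_1\le\theta_Q\le\Theta$, $f_Q\le\lambda$ and $\ep\le\lambda r_k$, then
\begin{equation}\label{eq:bounded}
\#\{Q':\theta_{Q'}\ge\theta_Q-\lambda\}\le C_nL^{n-2}.
\end{equation}
Here $C_nL^{n-2}$ is an upper bound for the number of children that meet one affine subspace of dimension $n-2$.

Suppose that this fails along $\lambda_j\to0$, and normalize so that $r_k=1$ and $x_Q=0$. Along a subsequence, the children counted in \eqref{eq:bounded} are the same, the points attaining $\theta_{Q'}$ converge, and $\theta_Q\to\bar\theta\ge\theta_1$. By Lemma \ref{lem:cpt}, the states converge to a limit state in $B_1^+$.

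Among the limit points there are $n$ affinely independent ones, $y^0,\dots,y^{n-1}$. By \eqref{eq:mono2},
\[
\theta(y^i,1/L)\ge\bar\theta\ge\theta(y^i,1/2).
\]
Hence $\D(y^i,\frac12)=0$, and $\theta(y^i,\cdot)\equiv\bar\theta$ on $(0,\frac12]$. Lemma \ref{lem:split}, applied in $B^+_{1/4}(y^0)$, gives $\bar\theta\in\{0,\theta_*\}$. This contradicts $\bar\theta\ge\theta_1$.

\subsection{The iteration}
Given $L$, choose $\Theta>\theta_1$ with $C_L(2/\Theta)^q\le1$, where $C_L$ is the constant in \eqref{eq:large}. Take $\lambda$ as in \eqref{eq:bounded}, and choose $K$ with $L^ne^{-K\lambda}\le1$. Define the weight
\[
w(t)=(t-\theta_1)_+\,t^{q-1}e^{K\min(t,\Theta)} .
\]
Then $w(t)/t^q$ is nondecreasing and bounded, and $w'(t)\le C_{L,\eta}t^{q-1}$. We claim that, if $\ep\le\lambda r_k$,
\begin{equation}\label{eq:step}
\sum_{Q'}w(\theta_{Q'})\le CL^{n-\alpha q}\,w(\theta_Q)+C_{L,\eta}\,f_Q\,\theta_Q^{q-1},
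\end{equation}
with $C$ independent of $L$ and $\eta$.

Let $t_{Q'}=\min(\theta_{Q'},\theta_Q)$. By \eqref{eq:child}, $w(\theta_{Q'})\le w(t_{Q'})+C_{L,\eta}f_Q\theta_Q^{q-1}$. So it suffices to bound $\sum w(t_{Q'})$. This sum is zero if $\theta_Q\le\theta_1$. Otherwise there are three cases.
\begin{itemize}
\item If $f_Q\ge\lambda\theta_Q/\Theta$, the sum is at most $L^nw(\theta_Q)\le C_{L,\eta}f_Q\theta_Q^{q-1}$.
\item If $f_Q<\lambda\theta_Q/\Theta$ and $\theta_Q\ge\Theta$, then \eqref{eq:large} gives $\sum t_{Q'}^q\le CL^{n-\alpha q}\theta_Q^q$. We conclude by the monotonicity of $w(t)/t^q$.
\item If $f_Q<\lambda\theta_Q/\Theta$ and $\theta_Q<\Theta$, then \eqref{eq:bounded} applies. The children counted there contribute at most $C_nL^{n-2}w(\theta_Q)$. The others contribute at most $L^ne^{-K\lambda}w(\theta_Q)\le w(\theta_Q)$. We conclude since $\alpha q\le2$.
\end{itemize}
This proves \eqref{eq:step}.

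Now fix $L$ so that $CL^{1+\gamma-\alpha q}\le\frac12$, and let
\[
Z_k=r_k^{n-1-\gamma}\sum_{Q\in\mathcal Q_k}w(\theta_Q).
\]
We have $\theta_Q\le E_0r_k^{\alpha-n}$ and $\sum_Qf_Q\le Cr_k^{1+\alpha-n}\|F\|$. So \eqref{eq:step} gives
\[
Z_{k+1}\le\tfrac12Z_k+C_\eta\,r_k^{\alpha-\gamma-(n-\alpha)(q-1)}\|F\|\le\tfrac12Z_k+C_\eta\|F\| .
\]
Also $Z_0\le C_\eta$, since $\sum_{Q\in\mathcal Q_0}\theta_Q\le CE_0$. There are at most $C_\eta$ steps with $\ep\le r_k<\ep/\lambda$. For them we use the trivial bound $\sum w(t_{Q'})\le L^nw(\theta_Q)$. Thus
\begin{equation}\label{eq:Z}
Z_k\le C_\eta(1+\|F\|)\qquad\text{whenever }r_k\ge\ep .
\end{equation}

Let $\ep\le z\le1$ and $r=z/\eta$. The set of $x$ for which the force condition of regularity fails at $(x,z)$ has measure at most $C_\eta z^{1+\alpha}\|F\|$, by Chebyshev's inequality. If the density condition fails, then $x$ is within distance $r$ of a point $y$ with $\theta(y,r)>\theta_*+\eta$.

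If $r>1$, then $z>\eta$, and by Vitali's lemma these points $x$ have measure at most $C_\eta$. If $r_{k+1}<r\le r_k$, then by \eqref{eq:mono2} a cube $Q\in\mathcal Q_k$ containing $y$ has $\theta_Q\ge\theta_*+\frac34\eta$ or $f_Q\ge c\eta$. By \eqref{eq:Z} and the bound on $\sum f_Q$, there are at most $C_\eta r_k^{1+\gamma-n}(1+\|F\|)$ such cubes. Their $r$-neighborhood has measure at most $C_\eta z^{1+\gamma}(1+\|F\|)$.\qed

\begin{rem}\label{rem:alls}
Let $s\in(0,\frac12)$ be arbitrary, and suppose that the densities satisfy $\theta(x,r)<\Theta$ for all $x$ and all $r\le1$, uniformly in $t\ge t_\ep$ and in $\ep$. Then \eqref{eq:large} is not needed, and the iteration works with $q=2/\alpha$ and any $\gamma<\alpha$. Under this additional hypothesis, Theorem \ref{thm:main} therefore holds for all $s\in(0,\frac12)$, with constants depending on $\Theta$.
\end{rem}

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

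Here $\frac n{n+2}<\alpha<\frac n{n+1}$. We use the elementary inequalities
\begin{equation}\label{eq:elem}
P_\alpha(A\triangle A')\le P_\alpha(A)+P_\alpha(A'),\qquad P_\alpha(A)\le C|A|^{1-\alpha}\Per(A)^\alpha .
\end{equation}
For $0\le r_1\le\dots\le r_N$, not all zero, let
\[
\Omega=B_{r_1}\triangle\cdots\triangle B_{r_N},\qquad\mathcal C=\sum_ir_i^{n+1}.
\]
By \eqref{eq:elem}, the scale invariant ratio $P_\alpha(\Omega)/\mathcal C^{(n-\alpha)/(n+1)}$ is continuous in the radii. So it attains a maximum $m_N$.

We show by induction that maximizers have distinct positive radii. This is clear for $N=1$. Add a small radius $\rho$ to a maximizer with $N$ radii. This increases $P_\alpha$ by $c\rho^{n-\alpha}-O(\rho^n)$ and $\mathcal C$ by $\rho^{n+1}$. So $m_{N+1}>m_N$. On the other hand, a list of $N+1$ radii with a zero or a repetition describes the same set as a shorter list, with no larger $\mathcal C$. Its ratio is at most $m_N$.

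Take a maximizer and scale it so that $P_\alpha(\Omega)=1$. The Lagrange condition reads $H_\alpha=\lambda\,x\cdot\nu$ on $\partial\Omega$. By homogeneity,
\[
n-\alpha=\int_{\partial\Omega}H_\alpha\,x\cdot\nu\,d\Hn=\lambda\,\Hn(\partial B_1)\,\mathcal C .
\]
Hence $\Omega^N_t=(1-t/T_N)^{1/(1+\alpha)}\,\Omega$ solves the flow, where
\[
T_N=\frac2{c_0(1+\alpha)\lambda}=c\,\mathcal C .
\]

Let $L=N^{-\alpha/(n-\alpha)}$. The equally spaced radii $iL/N$ have $P_\alpha\ge cL^{n-\alpha}N^\alpha=c$ and $\mathcal C\le NL^{n+1}$. By maximality, our set satisfies $\mathcal C\le CNL^{n+1}$.

For $j\in\mathbb Z$, let $N_j$ be the number of radii in $(2^{j-1}L,2^jL]$. Then $N_j/N\le\min(1,C2^{-j(n+1)})$. Grouping the balls according to $j$ and using \eqref{eq:elem}, we find
\[
1=P_\alpha(\Omega)\le C\sum_j(2^jL)^{n-\alpha}N_j^\alpha=C\sum_j2^{j(n-\alpha)}\Big(\frac{N_j}N\Big)^\alpha .
\]
The terms are bounded by $2^{j(n-\alpha)}$ for $j\le0$, and by $C2^{j(n-\alpha(n+2))}$ for $j\ge0$. Both bounds are summable, since $\alpha>\frac n{n+2}$. So $N_j\ge cN$ for some $j$ with $|j|\le C$. Consequently,
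\[
\Per(\Omega)\ge cNL^{n-1},\qquad cNL^{n+1}\le T_N\le CNL^{n+1}.
\]

Since $NL^{n+1}=N^{(n-\alpha(n+2))/(n-\alpha)}\to0$, for large $N$ we have $T_N<1$ and $r_N<1$. Finally,
\[
\int_0^{T_N}\Per(\Omega_t^N)\,dt\ge cN^2L^{2n}=cN^{2(n-\alpha(n+1))/(n-\alpha)}\to\infty,
\]
because $\alpha<\frac n{n+1}$.\qed

\end{document}
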